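\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\let\scr=\mathcal
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\SHS}{\mathcal{SH}^{S^1}\!}
\newcommand{\Spc}{\mathcal S\mathrm{pc}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\HI}{\mathbf{HI}}
\newcommand{\Fr}{\mathrm{Fr}}
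\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\upi}{\underline{\pi}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator*{\colim}{colim}

\title{$\P^1$-stabilization of motivic spaces in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an EHP sequence for $\P^1$-stabilization over perfect fields of characteristic not $2$. It compares unstable and $\P^1$-stable homotopy sheaves in about twice the range of the motivic Freudenthal theorem. Over all perfect fields we prove a $\Gm$-Freudenthal theorem which includes weight one, and deduce the conservativity conjecture of Bachmann--Yakerson. We also disprove Morel's conjecture about transfers on first contractions.

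The positive results come from a transversality theorem for framed correspondences, which lets us filter $\Omega^\infty_{\P^1}\Sigma^\infty_{\P^1}$ by multiple point loci.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We collect background material in \S\ref{sec:prelim}. The geometric work is done in \S\ref{sec:multiple}, and \S\ref{sec:app} contains its consequences for the stabilization problem. We begin by describing these consequences.

\subsection{Stable and metastable homotopy sheaves}
Let $k$ be a perfect field and $\Spc(k)_*$ the $\infty$-category of pointed motivic spaces. Put $Q_n=\Omega^n_{\P^1}\Sigma^n_{\P^1}$ and $Q=\colim_n Q_n$. Bachmann \cite[Theorem 1.1]{Bac} showed that $\upi_0Q_n\scr X\to\upi_0Q\scr X$ is an isomorphism for $n\ge3$, and for $n=2$ in characteristic zero. The Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH} extends this, in characteristic zero, to $\upi_i$ for $i\le n-2$.

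Our main result describes what happens beyond this range. Write $D_2$ for the motivic extended square (see \S\ref{subsec:square}), and put
\[ \scr D_n\scr X=\Omega^n_{\P^1}QD_2(\Sigma^n_{\P^1}\scr X). \]
This is an $(n-1)$-connected infinite $\P^1$-loop space.

\begin{theorem}\label{thm:intro-ehp}
Let $k$ be a perfect field, $n\ge2$ and $\scr X\in\Spc(k)_*$.
\begin{enumerate}
\item The map $\upi_iQ_n\scr X\to\upi_iQ\scr X$ is an isomorphism for $i\le n-2$ and an epimorphism for $i=n-1$.
\item If $\chr(k)\ne2$, there is a natural long exact sequence
\[ \upi_{2n-2}Q_n\scr X\xrightarrow{E}\upi_{2n-2}Q\scr X\xrightarrow{H}\upi_{2n-2}\scr D_n\scr X\xrightarrow{P}\upi_{2n-3}Q_n\scr X\to\dots\to\upi_0Q\scr X\to0. \]
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:ehp} to $\Sigma^n_{\P^1}\scr X$ and contract $n$ times, using \S\ref{subsub:morel}.
\end{proof}

\begin{example}
By \eqref{eq:square-thom}, $\scr D_nS^0$ is obtained by applying $Q$ to the Thom space of $n$ copies of the tautological line bundle on the geometric classifying space $B\mu_2$. This Thom space takes the place of the stunted projective space $\mathbb{RP}^\infty/\mathbb{RP}^{n-1}$ in James's description of the metastable homotopy groups of spheres.
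\end{example}

The same method applies to the adjunction $\sigma^\infty:\SHS(k)\rightleftarrows\SH(k):\omega^\infty$ between $S^1$-spectra and $\P^1$-spectra. Let $\SHS(k)(d)_{\ge m}$ denote the subcategory generated under colimits and extensions by the objects $\Sigma^m\Sigma^\infty_{S^1}X_+\wedge\mathbb G_m^{\wedge d}$, for $X$ smooth, and let $\SHS(k)(d)$ be the localizing subcategory they generate.

\begin{theorem}\label{thm:intro-cons}
Let $k$ be a perfect field. For $d\ge1$ and $E\in\SHS(k)(d)_{\ge0}$, the cofiber of $E\to\omega^\infty\sigma^\infty E$ lies in $\SHS(k)(2d)_{\ge d}$. Consequently $\sigma^\infty$ is conservative on bounded below objects of $\SHS(k)(1)$.
\end{theorem}
\begin{proof}
See Theorem \ref{thm:freudenthal} and Corollary \ref{cor:consequences}.
\end{proof}

The last assertion was conjectured by Bachmann--Yakerson \cite{BY}. In \cite{Bac} it is proved in characteristic zero, and for $\SHS(k)(3)$ in positive characteristic.

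Theorem \ref{thm:intro-cons} also implies that $\SHS(k)(d)$ and $\SH(k)^\eff(d)$ have the same heart for $d\ge2$. This was expected for $d=1$ as well \cite[Conjecture 6.10]{BY}, in line with Morel's conjecture that the transfers on a first contraction $M_{-1}$ do not depend on a choice of generators (see \cite[Conjecture 4.1.13]{Feld}). Both statements are false.

\begin{theorem}\label{thm:intro-counter}
Let $k$ be a perfect field which has a quadratic extension. There is a strictly homotopy invariant sheaf $M$ such that the monogeneic transfers on $M_{-1}$ depend on the generator. Moreover $\omega^\infty:\SH(k)^\eff(1)^\heartsuit\to\SHS(k)(1)^\heartsuit$ is not essentially surjective.
\end{theorem}
\begin{proof}
See Theorem \ref{thm:counter}.
\end{proof}

\subsection{Multiple points and stabilization}
Let $Y=X_+\wedge T^d$, where $T=\A^1/(\A^1\setminus0)\simeq\P^1$. By work of Garkusha--Panin \cite{GP}, $QY$ is modelled by a sheaf whose sections over $U$ are finite morphisms $Z\to U$, where $Z$ is cut out in $\A^N_U$ by $N+d$ equations. For general equations $Z$ is smooth of dimension $\dim U-d$, and the fibers of length $\ge r$ occur in codimension $rd$, at least for $r\le3$. We show that the sheaf is the colimit of those $U$ on which this general behavior occurs. It can then be stratified as if it were a smooth scheme.

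Away from codimension $2d$, the map $Z\to U$ is an embedding, and this part of the sheaf is essentially $Y$. Away from codimension $3d$ there are two more strata, given by ordinary double points and Whitney umbrellas. The first produces $D_2Y$. The second cancels an error term which comes from the framings.

\subsection{Relation to other work}
The closest earlier result is \cite[Theorem 1]{ABH}. It gives Theorem \ref{thm:intro-ehp}(1) and the case $d\ge2$ of Theorem \ref{thm:intro-cons} in characteristic zero, and a variant holds after inverting the characteristic. The proof there rests on the geometry of motivic Eilenberg--Mac Lane spaces, which Bachmann--Hopkins \cite{BHop} have recently described at the characteristic. We therefore claim only a new proof for the stable range in weights $d\ge2$. The new results are the metastable range, weight one, and the counterexample. An extension to weight one is anticipated in the introduction of \cite{ABH}, with reference to unpublished work of Morel.

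The motivic EHP sequences of \cite{WW,AWW} concern suspension by $S^1$, rather than by $\P^1$. The topological model for Theorem \ref{thm:intro-ehp}(2) is due to James and Milgram (see \cite{Milgram}). Our argument borrows from differential topology both Thom's method of polynomial perturbation and the relation between multiple points and Hopf invariants \cite{KS}. The view of $QY$ as a moduli space of finite morphisms of codimension $d$ is taken from \cite{EHKSY3}.

\subsection{Notation and conventions}
The field $k$ is always perfect. We write $\Sm_k$ for the category of smooth separated $k$-schemes of finite type, and sheaves are taken in the Nisnevich topology. For an inclusion of presheaves $G'\subset G$, we write $G/G'$ for the cofiber of $G'_+\to G_+$. We often omit the motivic localization functor $\Lmot$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Connectivity and effectivity}

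\subsubsection{Homotopy sheaves}\label{subsub:morel}
We use the following results of Morel \cite{Mor05,Mor12}. The category $\HI(k)$ of strictly homotopy invariant sheaves is closed under kernels, cokernels and extensions. Sections of such sheaves are determined at generic points, and the contraction $M\mapsto M_{-1}$ is exact. The functor $\Lmot$ preserves connectivity, both for sheaves of spaces and for sheaves of spectra. If $\scr Y\in\Spc(k)_*$ is simply connected, then its homotopy sheaves lie in $\HI(k)$, and
\[ \upi_i\Omega^n_{\P^1}\scr Y\simeq\upi_{i+n}(\scr Y)_{-n}. \]

\subsubsection{The $t$-structures}\label{subsub:t}
The subcategory $\SHS(k)(d)_{\ge0}$ is the non-negative part of a $t$-structure on $\SHS(k)(d)$. The images of its generators define $\SH(k)^\eff(d)\subset\SH(k)$ and its $t$-structure. By \cite[\S6.1]{BY} we have $\SHS(k)(d)_{\ge0}=\SHS(k)(d)\cap\SHS(k)_{\ge0}$, and the functors
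\[ \Omega^d_{\Gm}:\SHS(k)(d)\to\SHS(k),\qquad \omega^\infty:\SH(k)^\eff(d)\to\SHS(k)(d) \]
are conservative and $t$-exact. We write $f_d$ for the right adjoints of the inclusions of $\SHS(k)(d)$ and $\SH(k)^\eff(d)$, and $s_d$ for the cofiber of $f_{d+1}\to f_d$.

We abbreviate
\[ \scr C_c=\SHS(k)(c)_{\ge c},\qquad \scr C^\st_c=\SH(k)^\eff(c)_{\ge c}. \]
These categories are generated under colimits and extensions by the objects $X_+\wedge T^c$, and are closed under retracts. We have $\scr C_{c+1}\subset\Sigma^{-1}\scr C_{c+1}\subset\scr C_c$, and likewise for $\scr C^\st$. Also $\sigma^\infty\scr C_c\subset\scr C_c^\st$ and $\omega^\infty\scr C_c^\st\subset\scr C_c$. A pointed presheaf is said to lie in $\scr C_c$ or $\scr C_c^\st$ if its suspension spectrum does.

Let $\scr S_d\subset\Spc(k)_*$ be generated under colimits by the spaces $X_+\wedge T^d$, with $X$ smooth and affine. It contains all $d$-fold $\P^1$-suspensions. The generators are closed under finite sums, so they generate $\scr S_d$ under sifted colimits.

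\subsubsection{Thom spaces and purity}\label{subsub:purity}
For a vector bundle $\xi$ on a presheaf $S$, put $\Th_S(\xi)=\colim_{U\to S}\Th(\xi|_U)\in\Spc(k)_*$. As a functor of presheaves over $S$, this preserves colimits and inverts Zariski local equivalences.

For a closed immersion $Z\subset U$ in $\Sm_k$ there is the purity equivalence $U/(U\setminus Z)\simeq\Th(N_{Z/U})$. It is functorial in cartesian morphisms of such pairs \cite[\S3, Theorem 2.23]{MV}, \cite[Theorem 3.23]{Hoy}.

\begin{lemma}\label{lem:codim}
Let $\xi$ be a vector bundle of rank $r$ on $U\in\Sm_k$, and let $Z\subset U$ be closed of codimension $\ge c$. Then $\Th_U(\xi)/\Th_{U\setminus Z}(\xi)\in\scr C_{r+c}$.
\end{lemma}
\begin{proof}
Replacing $U$ by the total space of $\xi$, we may assume that $r=0$. As $k$ is perfect, $Z$ has a finite filtration by closed subsets whose successive differences are smooth with trivial normal bundle. Now use purity.
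\end{proof}

\subsection{Framed correspondences}\label{subsec:framed}
For a pointed sheaf of sets $Y$, let $\Fr_N(Y)$ be the sheaf of pointed maps $(\P^1,\infty)^{\wedge N}\to Y\wedge T^N$. Put $\Fr(Y)=\colim_N\Fr_N(Y)$. There are natural maps $Y\to\Fr(Y)\to QY$.

Suppose that $Y=X_+\wedge T^d$ with $X\in\Sm_k$. Voevodsky's lemma (see \cite[\S3]{GP} or \cite[Appendix A]{EHKSY1}) identifies $\Fr_N(Y)(U)$ with the set of quadruples $(Z,W,\varphi,g)$, up to refinement of $W$. Here $Z\subset\A^N_U$ is closed and finite over $U$, the map $W\to\A^N_U$ is an \'etale neighborhood of $Z$, and
\[ \varphi:W\to\A^{N+d},\qquad g:W\to X \]
are morphisms with $Z=\varphi^{-1}(0)$. The corresponding map of sheaves is the collapse onto $W/(W\setminus Z)$, followed by $(g,\varphi)$. We always give $Z$ the scheme structure defined by $\varphi$. If $U$ is affine, then $W$ can be taken affine.

\begin{theorem}\label{thm:GP}
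\leavevmode
\begin{enumerate}
\item For $d\ge1$ and $Y=X_+\wedge T^d$, the map $\Fr(Y)\to QY$ is a motivic equivalence.
\item The functor $Q:\Spc(k)_*\to\Spc(k)_*$ preserves sifted colimits.
\end{enumerate}
\end{theorem}
For infinite $k$, part (1) is due to Garkusha--Panin \cite[Theorem 10.1]{GP}. For arbitrary perfect $k$ see \cite[\S2.4, \S3.2]{EHKSY3}. Part (2) is a consequence of the recognition principle \cite[\S3.5]{EHKSY1}.

\subsection{The extended square}\label{subsec:square}
Let $B_N$ be the scheme of \'etale subschemes $\Gamma\subset\A^N$ of degree $2$. Its universal double cover $p:\tilde B_N\to B_N$ is the scheme of ordered pairs of distinct points. For a sheaf $Y$, define
\[ R_NY(U)=\{(\Gamma,y)\mid\Gamma\in B_N(U),\ y\in Y(\Gamma)\}. \]
If $Y$ is a smooth quasi-projective scheme then so is $R_NY$, being a Weil restriction along $p$.

\begin{construction}\label{cons:J}
Let $Y$ be a pointed sheaf of sets, and put $\partial R_NY=B_N\amalg_{\tilde B_N}(\tilde B_N\times Y)$. We map this to $R_NY$ by sending $((a,b),y)$ to the subscheme $\{a,b\}$, labelled by $y$ at $a$ and by the base point at $b$. On stalks one sees that this map is injective. We also map $\partial R_NY$ to $\A^N_+\wedge Y$, by sending $((a,b),y)$ to $(a,y)$ and collapsing $B_N$. Set
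\[ D_2^NY=R_NY/\partial R_NY,\qquad J^NY=R_NY\amalg_{\partial R_NY}(\A^N_+\wedge Y). \]
There is a cofiber sequence $\A^N_+\wedge Y\to J^NY\to D_2^NY$.

Let $\Gamma\subset\A^N_U$ be finite \'etale over $U$, and let $s$ be the tautological section of $\A^N_\Gamma$. An open neighborhood of $s$ in $\A^N_\Gamma$ is an \'etale neighborhood of $\Gamma$ in $\A^N_U$. On it, the equations $x-s$ define a map $U_+\wedge(\P^1)^{\wedge N}\to\Gamma_+\wedge T^N$. Composing with $y\in Y(\Gamma)$ gives an element of $\Fr_N(Y)(U)$. The cases of degree $2$ and degree $1$ agree on $\partial R_NY$, and so define a natural map
\[ J^NY\to\Fr_N(Y). \]
Everything is compatible with increasing $N$. We put $J=\colim_NJ^N$ and $D_2=\colim_ND_2^N$.
\end{construction}

We apply these constructions levelwise to simplicial sheaves. A finite scheme over a henselian local scheme is a finite sum of henselian local schemes. Hence $R_N$ preserves stalkwise equivalences and sifted homotopy colimits. It also preserves $\A^1$-homotopies. It therefore sends $Y\to\mathrm{Sing}^{\A^1}Y$, and hence $Y\to\Lmot Y$, to a motivic equivalence. The pushouts above are along monomorphisms, so the same properties hold for $J$ and $D_2$.

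We thus obtain endofunctors $J$ and $D_2$ of $\Spc(k)_*$ which preserve sifted colimits, a natural cofiber sequence $\scr Y\to J\scr Y\to D_2\scr Y$, and a natural map $J\scr Y\to Q\scr Y$ under $\scr Y$. The functor $D_2$ is the configuration space model of the second motivic extended power (compare \cite{BEH}).

For $Y=X_+\wedge T^d$ with $X$ affine, we have
\begin{equation}\label{eq:square-thom}
D_2^NY\simeq\frac{R_N(X\times\A^d)}{R_N(X\times\A^d)\setminus R_N(X\times0)}=\Th_{R_NX}(p_*\scr O^d).
\end{equation}
Indeed, over a henselian local scheme, a section of either side other than the base point consists of some $\Gamma$ and a map $\Gamma\to X\times\A^d$ sending every closed point into $X\times0$. It follows that $D_2\scr Y\in\scr C_{2d}$ for all $\scr Y\in\scr S_d$.

\section{Multiple points of framed correspondences}\label{sec:multiple}
This section is devoted to the following result.

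\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\scr Y\in\scr S_d$.
\begin{enumerate}
\item The cofiber of $\scr Y\to Q\scr Y$ lies in $\scr C_{2d}$.
\item If $\chr(k)\ne2$, then the cofiber of $J\scr Y\to Q\scr Y$ lies in $\scr C^\st_{3d}$.
\end{enumerate}
\end{theorem}
In Corollary \ref{cor:metastable} we will replace $\scr C_{3d}^\st$ by $\scr C_{3d}$.

Fix $N,d\ge1$ and a smooth affine scheme $X$. Put $Y=X_+\wedge T^d$ and $F=\Fr_N(Y)$. Given $\alpha\in F(U)$ and a subfunctor $G\subset F$, write $G_U=G\times_FU$. Let $F^{\le r}\subset F$ be the open subfunctor on which all fibers of $Z\to U$ have degree $\le r$. Let $F^\unr$ be the open subfunctor on which $Z\to U$ is unramified. Thus $F^{\le0}=*$ and $F^{\le1}\subset F^\unr$.

\subsection{Transversality}
For $r=1,2,3$, the Hilbert scheme $H_r$ of subschemes of $\A^N$ of degree $r$ is smooth of dimension $rN$ \cite[Chapter 7]{FGA}. The scheme $H'=\A^N\times\P^{N-1}$ also carries a family of subschemes, of degree $r=2$. Its member $\Gamma(s,\ell)$ is the first order neighborhood of $s$ in the line through $s$ with direction $\ell$.

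Let $H$ be one of these four schemes, $\Gamma$ its family, and $r$ the degree of $\Gamma$. For $\alpha\in F(U)$, let $H(\alpha)\subset U\times H$ be the closed subscheme defined by the condition $\Gamma\subset Z$.

\begin{definition}
We call $\alpha$ \emph{generic} if, for each of the four choices of $H$, the scheme $H(\alpha)$ is smooth of pure codimension $r(N+d)$ in $U\times H$, or empty. Let $\scr G$ be the category of pairs $(U,\alpha)$ with $U$ smooth affine and $\alpha$ generic. Its morphisms are all morphisms of schemes over $F$.
\end{definition}

\begin{proposition}\label{prop:transversality}
The map of presheaves of spaces $\colim_{(U,\alpha)\in\scr G}U\to F$ is an equivalence on smooth affine schemes. Hence so is $\colim_{\scr G}G_U\to G$, for every subfunctor $G\subset F$.
\end{proposition}
\begin{proof}
The second assertion follows from the first by universality of colimits. To prove the first, we embed every correspondence functorially into a generic one.

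\emph{Step 1: perturbation.}
Let $P$ be the affine space of polynomial maps $\psi:\A^N\to\A^{N+d}$ of degree $\le2$. Let $U$ be smooth and affine, and $\alpha=(Z,W,\varphi,g)\in F(U)$ with $W$ affine. Write $U^+$ for the henselization of $U\times P$ along $U\times0$. Let $\tilde Z\subset W\times_UU^+$ be the zero scheme of $\varphi+\psi$.

The scheme $\tilde Z$ is affine of finite type over $U^+$, and its restriction to $U$ is the finite $U$-scheme $Z$. By Zariski's main theorem and lifting of idempotents \cite[Tags 09XH, 09XI]{Stacks}, there is an open and closed subscheme $Z^+\subset\tilde Z$ which is finite over $U^+$ and contains $Z$. It is unique, because every non-empty finite $U^+$-scheme has a point over $U$. By Nakayama's lemma, $Z^+\to\A^N_{U^+}$ is a closed immersion.

The inclusion of $Z^+$ into its preimage in $W\times_UU^+$ is a section of a separated \'etale map, hence is open and closed. Remove from $W\times_UU^+$ the rest of this preimage, and also $\tilde Z\setminus Z^+$. What remains is an \'etale neighborhood of $Z^+$, in which $Z^+$ is cut out by $\varphi+\psi$. Together with $g$, these data descend to elements $\alpha_\Omega\in F(\Omega)$, for all sufficiently small affine \'etale neighborhoods $\Omega$ of $U\times0$ in $U\times P$.

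We obtain a pro-object $(U,\alpha)^+=\{(\Omega,\alpha_\Omega)\}$, and the zero section gives a map $(U,\alpha)\to(U,\alpha)^+$. Refining $W$ replaces $Z^+$ by a finite \'etale $Z^+$-scheme which is isomorphic to it over $U$, and so changes nothing. By uniqueness of $Z^+$, the construction is functorial in $(U,\alpha)$.

\emph{Step 2: $\alpha_\Omega$ is generic.}
Let $\tilde H\to U\times H$ classify lifts of $\Gamma\subset\A^N_U$ to $W$. This is a Weil restriction of an affine \'etale scheme, hence is affine and \'etale over $U\times H$. On $\tilde H\times P$, restricting $\varphi+\psi$ to $\Gamma$ gives a section of the vector bundle $\scr O_\Gamma^{N+d}$, of rank $r(N+d)$.

Since $r\le3$, polynomials of degree $\le2$ generate the module $\scr O_\Gamma$. So the section is affine linear and surjective in the variable $\psi$, and its zero scheme is smooth of codimension $r(N+d)$. The scheme $H(\alpha_\Omega)$ is open in the pullback of this zero scheme along the \'etale map $\Omega\to U\times P$. This proves the claim.

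\emph{Step 3: conclusion.}
Let $U_0$ be smooth affine and $\beta\in F(U_0)$. The fiber over $\beta$ of the map in the statement is the classifying space of the category $\scr K$ of maps $(U_0,\beta)\to(U,\alpha)$, with $(U,\alpha)\in\scr G$. We must show that $\scr K$ is weakly contractible.

By Steps 1 and 2, we have a functor $x\mapsto x^+$ from $\scr K$ to $\mathrm{Pro}(\scr K)$, an object $(U_0,\beta)^+\in\mathrm{Pro}(\scr K)$, and natural maps
\[ x\longrightarrow x^+\longleftarrow(U_0,\beta)^+. \]
Let $\scr K'\subset\mathrm{Pro}(\scr K)$ be the full subcategory on all these objects. It is non-empty, and the displayed maps show that $\scr K\to\scr K'$ is null-homotopic. On the other hand, for every pro-object $x'$ the category of maps from $x'$ to objects of $\scr K$ is cofiltered. So $\scr K\to\scr K'$ is a weak equivalence by Quillen's Theorem A. Hence $\scr K$ is weakly contractible.
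\end{proof}

\begin{corollary}\label{cor:codim}
Let $r\le2$, and let $G'\subset G\subset F$ be open subfunctors with $G\cap F^{\le r}\subset G'$. Then $G/G'\in\scr C_{(r+1)d}$.
\end{corollary}
\begin{proof}
We have $G/G'\simeq\colim_{\scr G}G_U/G'_U$. Over an algebraically closed field, a finite scheme of degree $>r$ has a subscheme of degree $r+1$. Thus $G_U\setminus G'_U$ lies in the image of $H_{r+1}(\alpha)$. For $U$ connected, this scheme is empty or of dimension $\dim U-(r+1)d$. Apply Lemma \ref{lem:codim}.
\end{proof}

\subsection{Three strata}
Let $\M$ be the affine space of linear maps $\A^N\to\A^{N+d}$. Let $\M^{\le i}$ be the open subscheme where the kernel has dimension $\le i$. Its closed subscheme $\M^i$, where the rank is exactly $N-i$, is smooth of codimension $i(d+i)$. Put $V=\M^0$, and let $b_0\in V$ be the inclusion of the last $N$ coordinates. With $b$ denoting the universal linear map, we have vector bundles
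\[ \scr E=\coker b\ \text{ on }V,\qquad\scr W=\mathrm{Hom}((\ker b)^{\otimes2},\coker b)\ \text{ on }\M^1, \]
of ranks $d$ and $d+1$. Write $\scr W^\times$ for the complement of the zero section. For a correspondence $(Z,W,\varphi,g)$, differentiation in the $\A^N$-direction gives a map $\partial\varphi:W\to\M$.

For $r=1,2$, let $S_r\subset F^\unr\cap F^{\le r}$ be the closed subfunctor on which $Z\to U$ is locally free of degree $r$, hence \'etale. Its complement is $F^{\le r-1}$. Restricting $(g,\partial\varphi)$ to $Z$ defines maps
\[ \lambda_1:S_1\to X\times V,\qquad\lambda_2:S_2\to R_N(X\times V). \]

We define the third stratum only if $\chr(k)\ne2$. In this case $H'\to H_2$ is a closed immersion with complement $B_N$. Indeed, a subscheme of degree $2$ spans a line, and on each line the map is $s\mapsto x^2-2sx+s^2$. Let $S'\subset F^{\le2}$ be the closed subfunctor on which $Z=\Gamma(s,\ell)$ for some, necessarily unique, $(s,\ell)$. Its complement is $F^\unr\cap F^{\le2}$.

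Consider a germ $\varphi$ along a section $s$ of $\A^N_U$, with $\varphi(s)=0$ and $\partial\varphi(s)\in\M^1(U)$. Let $\ell$ be the kernel of $\partial\varphi(s)$. The quadratic Taylor term of $\varphi$ induces a section $q$ of $\scr W$. We claim that
\begin{equation}\label{eq:umbrella}
\varphi\text{ cuts out }\Gamma(s,\ell)\text{ near }s\iff q\text{ vanishes nowhere}.
\end{equation}
Locally we may choose coordinates in which $s$ has ideal $\mathfrak m=(x_1,\dots,x_N)$ and $\Gamma(s,\ell)$ has ideal $I=(x_1^2,x_2,\dots,x_N)$. After a change of basis in the target, the components of $\varphi$ are congruent modulo $\mathfrak mI$ to $x_j+c_jx_1^2$, for $2\le j\le N$, and to $q_jx_1^2$, for $0\le j\le d$. So \eqref{eq:umbrella} follows from Nakayama's lemma. In particular $(g(s),\partial\varphi(s),q)$ defines a map
\[ \lambda':S'\to X\times\scr W^\times. \]

\begin{lemma}\label{lem:strata}
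Let $\lambda$ be one of $\lambda_1,\lambda_2,\lambda'$, and let $\xi$ be a vector bundle on its target. Then $\Th(\lambda^*\xi)\to\Th(\xi)$ is a motivic equivalence.
\end{lemma}
\begin{proof}
It suffices to show that the pullback of $\lambda$ to any smooth affine scheme $U$ is an $\A^1$-homotopy equivalence over $U$.

For $\lambda_1$ and $\lambda'$, this pullback classifies a section $s$ of $\A^N$ together with germs $\varphi,g$ along $s$. They are subject to $\varphi(s)=0$ and to having prescribed $g(s)$, $\partial\varphi(s)$ and, for $\lambda'$, prescribed $q$. There is no further condition, by Nakayama's lemma and \eqref{eq:umbrella} respectively. We contract this presheaf in three steps. First translate $s$ to $0$. Next use $g(tx)$ to deform $g$ to a germ which is constant in $x$. Finally, since $U$ is affine, we can fix a polynomial map $\varphi_0$ over $U$ of degree $\le2$ with the prescribed invariants, and use $t\varphi+(1-t)\varphi_0$. All three homotopies preserve the invariants and commute with base change.

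For $\lambda_2$, the support $\Gamma$ is fixed. As in Construction \ref{cons:J}, a germ along $\Gamma\subset\A^N_U$ is the same as a germ along the tautological section of $\A^N_\Gamma$. Take this section as the origin, and apply the last two homotopies over $\Gamma$.
\end{proof}

Over $F^{\le r}_U$, the module $\scr O_Z$ is locally generated by $r$ elements. So after any base change, a surjection from it to a locally free module of rank $r$ is an isomorphism. It follows that
\begin{equation}\label{eq:strata-hilb}
S_{r,U}\simeq H_r(\alpha)|_{(F^\unr\cap F^{\le r})_U},\qquad S'_U\simeq H'(\alpha)|_{F^{\le2}_U}.
\end{equation}
For generic $\alpha$ these schemes are smooth, of codimensions $rd$ and $2d+1$ in $U$.

\begin{lemma}\label{lem:layers}
There are motivic equivalences
\[ F^{\le1}\simeq X_+\wedge\Th_V(\scr E),\qquad(F^\unr\cap F^{\le2})/F^{\le1}\simeq\Th_{R_N(X\times V)}(p_*\scr E). \]
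Under them, the maps from $Y$ and from $D_2^NY$ are induced by the inclusion $\{b_0\}\subset V$.
\end{lemma}
\begin{proof}
Let $\alpha$ be generic, and write $p:Z\to S_{r,U}$ for the \'etale cover of degree $r$. In the notation of Step 2 above, $S_{r,U}$ is cut out transversally in $\tilde H_r$ by the section $\varphi$ of $\scr O_\Gamma^{N+d}$. The relative tangent bundle of $\tilde H_r\to U$ restricts to $p_*\scr O^N$. This gives an exact sequence
\[ 0\to p_*\scr O^N\xrightarrow{\partial\varphi}p_*\scr O^{N+d}\to N_{S_{r,U}/U}\to0, \]
natural in $(U,\alpha)$. Apply purity and take the colimit over $\scr G$. By Proposition \ref{prop:transversality} we get $\Th_{S_1}(\lambda_1^*\scr E)$ and $\Th_{S_2}(\lambda_2^*p_*\scr E)$, and Lemma \ref{lem:strata} gives the asserted equivalences. They are compatible with purity for any generic correspondence, since a separated scheme is Zariski locally the colimit of its affine open subschemes.

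By \eqref{eq:square-thom}, the maps from $Y$ and $D_2^NY$ are induced by the tautological correspondences on $X\times\A^d$ and $R_N(X\times\A^d)$. These have equations $(a,x)$ and $(a,x-s)$, where $a$ is the label in $\A^d$, so $\partial\varphi=b_0$. Both are generic. Indeed, $H_1(\alpha)$ is the smooth scheme $\{a=0\}$, the scheme $H_2(\alpha)$ is empty in the first case and $R_N(X\times0)$ in the second, and $H_3(\alpha)$ and $H'(\alpha)$ are empty. The last assertion follows.
\end{proof}

\subsection{The stable range}
\begin{lemma}\label{lem:stiefel}
The inclusion $T^d\to\Th_V(\scr E)$ of the fiber over $b_0$ has cofiber in $\scr C_{2d}$.
\end{lemma}
\begin{proof}
Write $V_N$ for $V$, so that $V_0$ is a point. It suffices to treat the map of Thom spaces induced by $V_N\to V_{N+1}$, $b\mapsto b\oplus1$, for each $N\ge0$. Put $m=N+d$ and $A=\A^{m+1}\setminus0$, and let $V_{N+1}\to A$ be the smooth map given by the last column. For a smooth scheme $A'$ mapping to $A$, let $\Theta(A')$ be the Thom space of $\scr E$ over $A'\times_AV_{N+1}$. The fiber over the last basis vector $e$ is $V_N\times\A^N$, so we must show that $\Theta(A)/\Theta(e)\in\scr C_{2d}$.

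Let $O\subset A$ be the complement of the first coordinate axis. Let $\tilde O\to O$ be the affine bundle of pairs $(v,w)$ with $\sum_{i\ge2}w_iv_i=1$, and choose a rational point $\tilde e$ over $e$. There is a cofiber sequence
\[ \Theta(\tilde O)/\Theta(\tilde e)\to\Theta(A)/\Theta(e)\to\Theta(A)/\Theta(O). \]
The last term lies in $\scr C_{d+m}\subset\scr C_{2d}$ by Lemma \ref{lem:codim}. We show that the first map is null. The middle term is then $S^1$-stably a retract of the last one, and we are done.

Over $\tilde O$, a product of elementary matrices carries $v$ to the first basis vector: first use $w$ to make the first coordinate equal to $1$, and then clear the others. Multiplying the off-diagonal entries of all the factors by $t$, we obtain $\gamma'_t:\tilde O\to\mathrm{GL}_{m+1}$. Put $\gamma_t=\gamma'_t(\tilde e)^{-1}\gamma'_t$. Then $\gamma_0=1$, $\gamma_t(\tilde e)=1$ and $\gamma_1v=e$. The group $\mathrm{GL}_{m+1}$ acts on $V_{N+1}$ and on $\scr E$. So $\gamma_t$ deforms $\Theta(\tilde O)\to\Theta(A)$ into $\Theta(e)$, by a homotopy which is constant on $\Theta(\tilde e)$. This is the required null-homotopy.
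\end{proof}

\begin{proposition}\label{prop:stable}
The cofiber of $Y\to F$ lies in $\scr C_{2d}$.
\end{proposition}
\begin{proof}
This holds for $Y\to F^{\le1}$ by Lemmas \ref{lem:layers} and \ref{lem:stiefel}, and for $F^{\le1}\to F$ by Corollary \ref{cor:codim}.
\end{proof}

\subsection{The metastable range}
In this subsection $\chr(k)\ne2$. Replacing $g$ by $(g,\partial\varphi)$ defines a map $F\to\Fr_N(Y\wedge\M_+)$, or equivalently
\[ \epsilon:F\wedge(\P^1)^{\wedge N}\to Y\wedge T^N\wedge\M_+. \]
Near $Z$, the derivative takes values in $\M^{\le1}$ on $F^{\le2}$, in $V$ on $F^\unr$, and in $\{b_0\}$ on the image of $J^NY$. Hence $\epsilon$ restricts to maps between the corresponding subsheaves.

\begin{lemma}\label{lem:collapse}
\leavevmode
\begin{enumerate}
\item The map $F^{\le1}\wedge(\P^1)^{\wedge N}\to Y\wedge T^N\wedge V_+$ is a motivic equivalence.
\item The map $\big(F^{\le2}/(F^\unr\cap F^{\le2})\big)\wedge(\P^1)^{\wedge N}\to Y\wedge T^N\wedge(\M^{\le1}/V)$ has cofiber in $\scr C_{N+3d+2}$.
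\end{enumerate}
\end{lemma}
\begin{proof}
Put $(G,S,i)=(F^{\le1},S_1,0)$ in case (1), and $(G,S,i)=(F^{\le2},S',1)$ in case (2). Let $\alpha=(Z,W,\varphi,g)$ be generic. Let $W^\circ\subset W$ be the open subscheme lying over $G_U$ on which $\partial\varphi\in\M^{\le i}$. Consider
\[ j=(g,\varphi,\partial\varphi):W^\circ\to X\times\A^{N+d}\times\M^{\le i},\qquad Z^i=j^{-1}(X\times0\times\M^i). \]
The projection $Z^i\to S_U$ is an isomorphism by \eqref{eq:strata-hilb}. For $i=1$ this uses that the scheme of pairs $(b,\ell)\in\M^{\le1}\times\P^{N-1}$ with $b\ell=0$ is isomorphic to $\M^1$. Thus $Z^i$ is the graph of a map $s:S_U\to\A^N$. It is smooth, and its codimension in $W^\circ$ is the rank of the normal bundle $\xi=\scr O^{N+d}\oplus N_{\M^i/\M}$ of $X\times0\times\M^i$. Hence $N_{Z^i/W^\circ}\simeq j^*\xi$.

On $U$, the map we are studying is the collapse
\[ \big(G_U/(G_U\setminus S_U)\big)\wedge(\P^1)^{\wedge N}\to W^\circ/(W^\circ\setminus Z^i), \]
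followed by the map induced by $j$. The collapse is a motivic equivalence. Indeed, we may check this Zariski locally on $G_U$, where $s$ extends to $G_U$. Translating by the extension reduces us to $s=0$, and so to the equivalence $\P^1\simeq T$. By purity, the map induced by $j$ is $\Th_{S_U}(j^*\xi)\to\Th_{X\times\M^i}(\xi)$.

These identifications are functorial in triples $(U,\alpha,W)$. The category of such triples is fibered over $\scr G$ with cofiltered fibers, so the projection to $\scr G$ is cofinal \cite[Lemma 4.1.3.2]{HTT}. Passing to the colimit and using Proposition \ref{prop:transversality}, we identify the map in the statement with
\[ \Th_S(j^*\xi)\to\Th_{X\times\M^i}(\xi). \]
In case (1) this is an equivalence by Lemma \ref{lem:strata}. In case (2) the same lemma identifies the source with $\Th_{X\times\scr W^\times}(\xi)$. The cofiber is therefore $\Th_{X\times\M^1}(\xi\oplus\scr W)$, and $\xi\oplus\scr W$ has rank $N+3d+2$.
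\end{proof}

\begin{proposition}\label{prop:metastable}
The cofiber of $J^NY\to F$ lies in $\scr C^\st_{3d}$.
\end{proposition}
\begin{proof}
We work in $\SH(k)$ and omit $\Sigma^\infty$. Desuspending $\epsilon$ gives a commutative diagram
\[
\begin{CD}
J^NY @>>> F^\unr @>>> F\\
@V{\epsilon_0}VV @V{\epsilon_1}VV @V{\epsilon_2}VV\\
Y @>{b_0}>> Y\wedge V_+ @>>> Y\wedge\M_+.
\end{CD}
\]
Let $I_a$ be the fiber of $\epsilon_a$. The bottom composite is an equivalence, so $\cof(J^NY\to F)\simeq\cof(I_0\to I_2)$. We treat $I_0\to I_1$ and $I_1\to I_2$ separately.

\emph{Double points.}
The subsheaf $\A^N_+\wedge Y\subset J^NY$ maps to $F^{\le1}$, and $\epsilon_0$ restricts to an equivalence on it. By Lemma \ref{lem:collapse}(1), $\epsilon_1$ restricts to an equivalence on $F^{\le1}$. Hence the composites $I_0\to J^NY\to D_2^NY$ and $I_1\to F^\unr\to F^\unr/F^{\le1}$ are equivalences. They identify $I_0\to I_1$ with
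\[ D_2^NY\to(F^\unr\cap F^{\le2})/F^{\le1}\to F^\unr/F^{\le1}. \]
The second map has cofiber in $\scr C^\st_{3d}$ by Corollary \ref{cor:codim}. The first is described by Lemma \ref{lem:layers}. Over $R_N(X\times V)$, the exact sequence $0\to p_*\scr O^N\to p_*\scr O^{N+d}\to p_*\scr E\to0$ identifies the invertible Thom spectra of $p_*\scr E$ and $p_*\scr O^d$. So our first map becomes the first map in
\[ \Th_{R_N(X\times b_0)}(p_*\scr O^d)\to\Th_{R_N(X\times V)}(p_*\scr O^d)\to\Th_{R_N(X\times\M)}(p_*\scr O^d). \]
The composite is an equivalence, as $R_N(X\times\M)$ is a vector bundle over $R_NX$. The complement of $R_N(X\times V)$ in $R_N(X\times\M)$ has codimension $d+1$, as one sees after pulling back to $\tilde B_N$. By Lemma \ref{lem:codim}, the second map has cofiber in $\scr C^\st_{3d+1}$. So the first has cofiber in $\Sigma^{-1}\scr C^\st_{3d+1}\subset\scr C^\st_{3d}$.

\emph{Ramification.}
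The cofiber of $I_1\to I_2$ is the fiber of $F/F^\unr\to Y\wedge(\M/V)$. This is an extension of the fibers of
\[ F^{\le2}/(F^\unr\cap F^{\le2})\to Y\wedge(\M^{\le1}/V)\quad\text{and}\quad F/(F^\unr\cup F^{\le2})\to Y\wedge(\M/\M^{\le1}). \]
The first fiber lies in $\scr C^\st_{3d+1}$ by Lemma \ref{lem:collapse}(2). The source of the second map lies in $\scr C^\st_{3d}$ by Corollary \ref{cor:codim}, and its target lies in $\scr C^\st_{d+2(d+2)}$ by Lemma \ref{lem:codim}. Hence its fiber lies in $\scr C^\st_{3d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The functors $J$ and $Q$ preserve sifted colimits, so we may assume that $\scr Y=X_+\wedge T^d$ with $X$ affine. Take the colimit over $N$ in Propositions \ref{prop:stable} and \ref{prop:metastable}, and apply Theorem \ref{thm:GP}(1).
\end{proof}

\begin{remark}
In characteristic $2$ the map $H'\to H_2$ is not an immersion, and the proof of Lemma \ref{lem:collapse}(2) breaks down. We do not determine the metastable range in this case.
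\end{remark}

\section{Applications}\label{sec:app}
We treat $S^1$-spectra in \S\ref{subsec:spectra} and construct the EHP sequence in \S\ref{subsec:ehp}. The counterexample in \S\ref{subsec:counter} does not depend on \S\ref{sec:multiple}. Throughout, we put
\[ \Phi(\scr Y)=\Sigma^\infty_{S^1}\cof(\scr Y\to Q\scr Y)\in\SHS(k). \]

\subsection{The $\Gm$-Freudenthal theorem}\label{subsec:spectra}
\begin{theorem}\label{thm:freudenthal}
Let $d\ge1$, $m\in\Z$ and $E\in\SHS(k)(d)_{\ge m}$. Then
\[ \cof(E\to\omega^\infty\sigma^\infty E)\in\SHS(k)(2d)_{\ge m+d}. \]
\end{theorem}
\begin{proof}
The functor $\omega^\infty$ preserves colimits, since $\sigma^\infty$ preserves compact objects. After shifting, we may thus assume that $m=d$ and $E=\Sigma^\infty_{S^1}Y$, with $Y=X_+\wedge T^d$. The $n$-th space of the $S^1$-spectrum $\omega^\infty\sigma^\infty E$ is $Q(\Sigma^nY)$. So the cofiber in question is $\colim_n\Sigma^{-n}\Phi(\Sigma^nY)$, and it suffices to show that $\Phi(\Sigma^nY)\in\Sigma^n\scr C_{2d}$.

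Let $K_\bullet$ be the pointed simplicial set $\Delta^n/\partial\Delta^n$. Since $\Phi$ preserves sifted colimits, $\Phi(\Sigma^nY)$ is the realization of $\Phi(K_\bullet\wedge Y)$. The terms of this simplicial object lie in $\scr C_{2d}$ by Theorem \ref{thm:main}(1), and they vanish in degrees $<n$. The $j$-th layer of the skeletal filtration is the $j$-fold suspension of a retract of the $j$-th term. So all layers lie in $\Sigma^n\scr C_{2d}$.
\end{proof}

\begin{corollary}\label{cor:consequences}
Let $k$ be any perfect field.
\begin{enumerate}
\item The functor $\sigma^\infty$ is conservative on bounded below objects of $\SHS(k)(1)$.
\item For $d\ge2$, the functor $\omega^\infty:\SH(k)^\eff(d)_{[0,d-2]}\to\SHS(k)(d)_{[0,d-2]}$, between objects concentrated in degrees $0,\dots,d-2$, is an equivalence. In particular it is an equivalence on hearts.
\item For $n\ge1$ and any $E\in\SHS(k)$ we have $s_nE\simeq\omega^\infty s_n\sigma^\infty f_nE$.
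\end{enumerate}
\end{corollary}
\begin{proof}
(1) Suppose that $\sigma^\infty E=0$. If $E\in\SHS(k)(d)_{\ge m}$, then the theorem gives $E\in\SHS(k)(2d)_{\ge m+d-1}$. Starting from $d=1$ and iterating, we find that $E$ is $(m+2^j-j-1)$-connective for all $j$. Hence $E=0$.

(2) The left adjoint is $\tau_{\le d-2}\sigma^\infty$. Since $\omega^\infty$ is $t$-exact, the unit is the truncation of $E\to\omega^\infty\sigma^\infty E$. This map has fiber in $\SHS(k)(d)_{\ge d-1}$, so the unit is an equivalence. As the right adjoint is conservative, the claim follows.

(3) The cofiber of $f_nE\to\omega^\infty\sigma^\infty f_nE$ lies in $\SHS(k)(2n)\subset\SHS(k)(n+1)$, because this holds for the generators of $\SHS(k)(n)$. So the map is an equivalence on $s_n$. Finally $\omega^\infty$ commutes with $s_n$, since it preserves the effective subcategories and their right orthogonals.
\end{proof}

\begin{remark}
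By (3), every positive slice of an $S^1$-spectrum underlies a $\P^1$-spectrum. Levine \cite[Theorem 2]{Lev} showed, in characteristic zero, that these slices have filtrations whose layers have this property.
\end{remark}

\subsection{The EHP sequence}\label{subsec:ehp}
\begin{corollary}\label{cor:metastable}
Let $\chr(k)\ne2$, $d\ge1$ and $\scr Y\in\scr S_d$. Then the cofiber of $J\scr Y\to Q\scr Y$ lies in $\scr C_{3d}$.
\end{corollary}
\begin{proof}
Its $S^1$-suspension spectrum is $C=\cof(\Sigma^\infty_{S^1}D_2\scr Y\to\Phi(\scr Y))$, which lies in $\scr C_{2d}$. By Theorem \ref{thm:freudenthal}, the fiber of $C\to\omega^\infty\sigma^\infty C$ lies in $\Sigma^{-1}\scr C_{4d}\subset\scr C_{3d}$. The target lies in $\scr C_{3d}$ by Theorem \ref{thm:main}(2).
\end{proof}

\begin{theorem}\label{thm:ehp}
Let $d\ge2$ and $\scr Y\in\scr S_d$. The relative homotopy sheaves $\upi_i(Q\scr Y,\scr Y)$ vanish for $i<2d$. If $\chr(k)\ne2$, they are naturally isomorphic to $\upi_iQD_2\scr Y$ for $i\le3d-2$, so that there is a long exact sequence
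\[ \upi_{3d-2}\scr Y\to\upi_{3d-2}Q\scr Y\to\upi_{3d-2}QD_2\scr Y\to\upi_{3d-3}\scr Y\to\cdots. \]
\end{theorem}
\begin{proof}
Both $\scr Y$ and $Q\scr Y$ are $(d-1)$-connected, hence simply connected. By the long exact sequence of the pair, the sheaves $P_i=\upi_i(Q\scr Y,\scr Y)$ vanish for $i\le1$ and lie in $\HI(k)$ for $i\ge2$. Let $C$ be the suspension spectrum of the cofiber of $\scr Y\to Q\scr Y$, formed in Nisnevich sheaves without motivic localization. Thus $\Lmot C=\Phi(\scr Y)$. We use the following observation.
\begin{enumerate}
\item[$(*)$] If $\upi_iC\in\HI(k)$ for all $i\le m$, then $\upi_iC\simeq\upi_i\Phi(\scr Y)$ for all $i\le m$.
\end{enumerate}
Indeed, $\tau_{\le m}C$ is then motivically local, while $\Lmot\tau_{>m}C$ is $(m+1)$-connective.

Suppose that $P_m$ is the first non-zero relative homotopy sheaf. The relative Hurewicz theorem, applied on stalks, shows that the first non-zero homotopy sheaf of $C$ is $\upi_mC\simeq P_m$. By $(*)$ and Theorem \ref{thm:main}(1), we get $m\ge2d$.

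The pair is thus $(2d-1)$-connected. The classical Blakers--Massey and Freudenthal theorems, again applied on stalks, give $P_i\simeq\upi_iC$ for $i\le3d-2$. If $\chr(k)\ne2$, we obtain in this range
\[ P_i\simeq\upi_i\Phi(\scr Y)\simeq\upi_i\Sigma^\infty_{S^1}D_2\scr Y\simeq\upi_iQD_2\scr Y. \]
These isomorphisms come from $(*)$, from Corollary \ref{cor:metastable}, and from Theorem \ref{thm:freudenthal} applied to $\Sigma^\infty_{S^1}D_2\scr Y\in\scr C_{2d}$.
\end{proof}

\subsection{Transfers on first contractions}\label{subsec:counter}
We recall two operations (see \cite[\S2.1]{Bac}). Let $M\in\HI(k)$, and let $K/k$ be a finitely generated field. An element of $M_{-1}(K)$ is a section $m(t)$ of $M$ on $\mathbb G_{m,K}$ with $m(1)=0$. A unit $a\in K^\times$ acts by $(\langle a\rangle m)(t)=m(at)-m(a)$. A generator $x$ of a finite extension $L/K$ defines a closed point $z\in\P^1_K$, whose normal bundle is trivialized by the minimal polynomial. This gives the monogeneic transfer
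\[ \tau_x:M_{-1}(L)\simeq H^1_z(\P^1_K,M)\to H^1(\P^1_K,M)\simeq M_{-1}(K). \]

Our example comes from a central extension of a torus by $K_2$, of the kind studied by Brylinski--Deligne \cite{BD}.

\begin{construction}\label{cons:M}
Let $l/k$ be a quadratic field extension, and write $\pi:\Spec l\to\Spec k$. Put
\[ G=\pi_*\Gm,\qquad A=\coker(\Nm:\pi_*\underline K_2\to\underline K_2). \]
Both sheaves lie in $\HI(k)$. By the projection formula, $2A=0$ and $A_{-1}(K)=K^\times/\Nm(K\otimes_kl)^\times$, where the class of $a$ corresponds to the symbol $\{a,t\}$.

Choose a basis of $l/k$ and embed $G$ in $\mathrm{SL}_3$ by $u\mapsto\mathrm{diag}(u,\Nm(u)^{-1})$. Sheafifying the Steinberg group gives a central extension of $\mathrm{SL}$ by $\underline K_2$. We pull it back to $G$ and push it out to $A$, obtaining a central extension
\[ 1\to A\to M\to G\to1. \]
\end{construction}

\begin{lemma}\label{lem:M}
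The sheaf $M$ is abelian and strictly homotopy invariant. The inclusion $\Gm\subset G$ lifts to a map $h:\Gm\to M$ with $h(1)=0$ and $h(uv)=h(u)+h(v)+\{u,v\}$.
\end{lemma}
\begin{proof}
We use the standard properties of the Steinberg group \cite[\S\S8, 9, 14]{Milnor}. The commutator defines a map $G\times G\to A$. To see that it vanishes, it suffices to consider points over a field $K$.

Two commuting matrices $b,c\in\mathrm{GL}_n(K)$ determine an element of $K_2(K)$, namely the commutator of lifts of $\mathrm{diag}(b,b^{-1},1)$ and $\mathrm{diag}(c,1,c^{-1})$. This element is additive in block sums. For $b,c\in\mathrm{SL}_n(K)$ it is the commutator of lifts of $b$ and $c$. The transfer on $K_2$ is induced by restriction of scalars, so multiplication by $u,v\in(K\otimes_kl)^\times$ yields the element $\Nm\{u,v\}$. The commutator of lifts of $u,v\in G(K)$ is therefore
\[ \Nm\{u,v\}+\{\Nm u,\Nm v\}=\Nm\big(\{u,v\}+\{u,\Nm v\}\big), \]
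which is zero in $A(K)$. So $M$ is abelian, and it lies in $\HI(k)$ because $A$ and $G$ do.

For a scalar $u$, put $h(u)=h_{13}(u)h_{23}(u)$, using Steinberg's elements $h_{ij}$. This lifts $\mathrm{diag}(u,u,u^{-2})$. Each $h_{i3}$ is multiplicative up to $\pm\{u,v\}$, and the commutator of $h_{23}(u)$ and $h_{13}(v)$ is $\pm\{u,v\}$. Hence $h(uv)-h(u)-h(v)$ is an odd multiple of $\{u,v\}$. Since $2A=0$, the formula follows.
\end{proof}

\begin{theorem}\label{thm:counter}
Let $M$ be as in Construction \ref{cons:M}. Let $K=k(a)$ be a rational function field, and $x$ a generator of $L=l(a)$ over $K$.
\begin{enumerate}
\item Units act trivially on $M_{-1}(L)$. There is $y\in M_{-1}(L)$ such that
\[ \tau_{ax}(y)=\langle a\rangle\tau_x(y)\ne\tau_x(y)=\tau_x(\langle a\rangle y). \]
\item The object $f_1M$ lies in $\SHS(k)(1)^\heartsuit$, but not in the essential image of $\omega^\infty$.
\end{enumerate}
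\end{theorem}
As units act trivially on $M_{-1}(L)$, the dependence on the generator cannot be removed by the usual normalization with the derivative of the minimal polynomial.
\begin{proof}
(1) We have $A_{-1}(L)=0$, so $M_{-1}(L)\simeq G_{-1}(L)=\Z^2$, on which units act trivially. Over $K$ there is an exact sequence
\[ 0\to K^\times/\Nm(L^\times)\to M_{-1}(K)\xrightarrow{\deg}\Z\to0, \]
and units act trivially on the left hand term. The section $m=h(t)$ has degree $1$, and by Lemma \ref{lem:M}
\[ \langle a\rangle m=h(at)-h(a)=m+\{a,t\}. \]
Norms from $L$ have even valuation at $a=0$, so $\{a,t\}\ne0$. Thus $\langle a\rangle$ fixes no element of degree $1$.

The transfer commutes with $M\to G$. For $G$, it is the map from divisors supported on the two points of $\P^1_L$ above $z$ to $\mathrm{Pic}(\P^1_L)=\Z$. Hence $\tau_x(y)$ has degree $1$ for some $y$, and then $\langle a\rangle\tau_x(y)\ne\tau_x(y)$.

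Finally, multiplication by $a$ on $\P^1_K$ carries the point defined by $x$ to the point defined by $ax$. It acts on $H^1(\P^1_K,M)$ by the involution $\langle a\rangle$. It changes the trivialization of the normal bundle by a unit of $L$, which acts trivially. So $\tau_{ax}=\langle a\rangle\tau_x$.

(2) We have $\Omega_{\Gm}f_1M\simeq M_{-1}$, so $f_1M$ lies in the heart by \S\ref{subsub:t}. The operations $\tau_x$ and $\langle a\rangle$ are induced by maps between pro-objects of $\SHS(k)(1)$, so they depend only on $f_1M$. After applying $\sigma^\infty$ these maps commute, because in $\SH(K)$ the class $\langle a\rangle$ is an endomorphism of the unit. If $f_1M$ were in the image of $\omega^\infty$, we would thus have $\tau_x(\langle a\rangle y)=\langle a\rangle\tau_x(y)$, contradicting (1).
\end{proof}

\begin{remark}
In particular the hypothesis $T_1(k)$ of \cite[\S4.1]{Bac} fails for finite fields, for number fields and for $\mathbb R$, and the bound $d\ge2$ in Corollary \ref{cor:consequences}(2) is optimal there for hearts. We do not decide the case $d=1$ over algebraically closed fields.
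\end{remark}

\end{document}
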